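\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\pa}{\partial_\alpha}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On global water waves of finite depth and their shallow-water approximation for all time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two-dimensional irrotational gravity water waves over a flat bottom, with or without a weak equatorial Coriolis force. We prove that the full free-surface Euler equations have global classical solutions for an open set of long-wave data of large amplitude. The data have uniformly positive depth, tend to constant states at infinity, and generate two strong rarefaction waves. The solutions stay within $O(\mu)$ of the corresponding shallow-water solutions uniformly for all $t\ge0$, where $\mu$ is the shallowness parameter, and they converge to the self-similar solution of the Riemann problem. The proof rests on a weighted energy estimate whose growth rate does not depend on the number of derivatives.
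\end{abstract}

\section{Introduction}

Shallow-water models are used in place of the Euler equations over very long times, but their rigorous justification is local in time. The main obstacle lies in the Euler equations themselves: in two dimensions and finite depth, little is known about the persistence of smooth solutions.

With gravity and a typical depth normalized to one, irrotational waves in the equatorial $f$-plane satisfy
\begin{equation}\label{euler}
\begin{cases}
u_t+uu_x+wu_z+2\Omega w=-\Pi_x, & 0<z<H(t,x),\\
w_t+uw_x+ww_z-2\Omega u=-\Pi_z-1, & 0<z<H(t,x),\\
u_x+w_z=0,\quad u_z=w_x, & 0<z<H(t,x),\\
\Pi=0,\quad H_t+uH_x=w, & z=H(t,x),\\
w=0,& z=0.
\end{cases}
\end{equation}
Here $\Omega$ is the rotation rate, and $\Omega=0$ is the classical water wave problem. From now on $u$ and $w$ denote the values of the velocity on the surface. Long waves with amplitude of order one and shallowness $\mu\ll1$ correspond to the data
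\begin{equation}\label{data}
H(0,x)=h_0(\sqrt\mu\,x),\qquad u(0,x)=u_0(\sqrt\mu\,x).
\end{equation}
In the slow variables $(\sqrt\mu\,t,\sqrt\mu\,x)$, the leading-order model is the shallow-water system
\begin{equation}\label{sw}
h_t+(hu)_x=0,\qquad u_t+uu_x+h_x+2\Omega h_t=0.
\end{equation}
Keeping the terms of order $\mu$ gives the rotation-Green--Naghdi equations.

For waves of amplitude $\varepsilon$ and $\Omega=0$, such models are justified on slow time intervals of length $O(1/\varepsilon)$ \cite{AL,CL,Ig}. See \cite{Me} for a Coriolis force and \cite{FM} for recent work on longer times. Chen, Gui and Liu \cite{CGL} derived the rotation-Camassa--Holm equation from the rotation-Green--Naghdi equations on the time scale $O(1/\varepsilon)$, and left aside the comparison with \eqref{euler}.

Small localized water waves are global in infinite depth \cite{AD,IT,IP}, following the almost global result \cite{Wu09}. The same holds in three dimensions over a flat bottom \cite{Wa}. These proofs rely on dispersive decay, which in two dimensions and finite depth is obstructed by arbitrarily small solitary waves. In that setting Harrop-Griffiths, Ifrim and Tataru \cite{HIT} proved a lifespan of order $\epsilon^{-2}$ for data of size $\epsilon$. There are also special global solutions, such as travelling and quasi-periodic waves \cite{BBHM}. To our knowledge, no open set of data has been shown to give global solutions.

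We construct such a set and justify \eqref{sw} on it for all time. For $\Omega=0$, a solution of \eqref{sw} stays smooth exactly when both Riemann invariants $u_0\pm2\sqrt{h_0}$ are nondecreasing \cite{CPZ,Lax,Lin}. We assume that they are strictly increasing, with algebraic tails, and that
\begin{equation}\label{strong}
u_0(+\infty)-u_0(-\infty)>2\sqrt{h_0(+\infty)}+2\sqrt{h_0(-\infty)}.
\end{equation}
An example is the flat surface $h_0\equiv1$ with $u_0(x)=2\int_0^x(1+y^2)^{-5/6}dy$. Our \emph{global existence} result, Theorem \ref{thm-global}, says that \eqref{euler}--\eqref{data} then has a global classical solution if $\mu$ and $|\Omega|$ are small. Our \emph{convergence} result, Theorem \ref{thm-just}, compares it with the solution $(h^0,u^0)$ of \eqref{sw}:
\[
\sup_{t\ge0,\ x\in\mathbb R}\big|(H,u)(t,x)-(h^0,u^0)(\sqrt\mu\,t,\sqrt\mu\,x)\big|\le C\mu .
\]
It also shows that the water wave converges to two rarefaction fans separated by a zone that dries as $t\to\infty$.

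Expansion is a known source of global solutions in gas dynamics \cite{Gr,HJ,Se}, where the whole fluid expands into vacuum. Here the velocity is bounded, and the water ahead of the fans keeps its depth and is hardly stretched. For dispersive equations, rarefaction waves of the KdV equation have been analysed by inverse scattering \cite{AELT}. The stretching and trapping of wave packets by a rarefaction fan, which motivates our proof, is described by modulation theory in \cite{CEH}.

We turn this stretching into an energy estimate. The strain in the fans is of order $1/t$, so each derivative can carry a weight $t^{4/7}$ without increasing the growth rate of the energy. Ahead of the fans we replace $t$ by a function of the Riemann invariants of the water wave itself. This function does not increase along rays, because group velocities lie between the two characteristic speeds. A similar use of monotone weights is familiar from \cite{MM}. Interpolation then shows that dispersion is a time-integrable perturbation of Lax's Riccati equations \cite{Lax}, which in turn supply the lower bound on the strain.

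Condition \eqref{strong} is essential to this argument. Without it, a constant state of positive depth forms between the fans, and short waves are no longer stretched there. We do not treat that case, nor small localized perturbations of still water.

Section \ref{sec-der} describes the data and reduces \eqref{euler} to a system on the free surface. Section \ref{sec-local} contains the local theory. Global existence is proved in Section \ref{sec-global}, and the approximation and the asymptotics in Section \ref{sec-just}.

\section{Derivation of the equations on the free surface}\label{sec-der}

We write $\delta=\sqrt\mu$ and $\jb{x}=(1+x^2)^{1/2}$. The integer $n\ge30$ is an absolute constant, fixed in Section \ref{sec-close}, and $N=n+10$.

\begin{definition}\label{def-data}
Let $0<\gamma\le\frac23$ and $K\ge1$. A pair $(h_0,u_0)$ belongs to $\mathcal A_{\gamma,K}$ if, with $r_\pm=u_0\pm2\sqrt{h_0}$,
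\begin{gather*}
K^{-1}\le h_0\le K,\qquad |u_0|\le K,\qquad |\partial_x^j(h_0,u_0)|\le K\jb{x}^{-\gamma-j}\quad(1\le j\le N),\\
r_\pm'\ge K^{-1}\jb{x}^{-1-\gamma},\qquad r_-(+\infty)-r_+(-\infty)\ge K^{-1}.
\end{gather*}
\end{definition}

The union of these classes over $K$ is open for the norm $\|f\|_\infty+\sum_{j=1}^N\|\jb{x}^{\gamma+j}\partial_x^jf\|_\infty$.

Put $c=\sqrt h$ and $\bar a=1-2\Omega u$. The characteristic speeds of \eqref{sw} are
\[
\lambda_\pm=u+\sigma_\pm,\qquad \sigma_\pm=-\Omega c^2\pm c\sqrt{\bar a+\Omega^2c^2}.
\]
Its Riemann invariants $R_\pm(u,c)$ are determined by
\[
\partial_cR_\pm=2\big(\Omega c\pm\sqrt{\bar a+\Omega^2c^2}\big)\partial_uR_\pm,\qquad R_\pm(u,0)=u.
\]
On any bounded part of the $(u,c)$-plane and for small $\Omega$, they are smooth coordinates, and
\begin{equation}\label{RI}
R_\pm=u\pm2c+O(\Omega),\qquad \lambda_\pm=\tfrac34R_\pm+\tfrac14R_\mp+O(\Omega),
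\end{equation}
with the same error bounds for derivatives. Moreover $R_+-R_-=(4+O(\Omega))c$.

We use conformal coordinates as in \cite{HIT,Wu97}. In the spirit of \cite{AM}, the unknowns will be the angle of the surface and its rate of stretching. With $D=-i\pa$, let
\[
\cT=i\tanh D,\qquad \Lambda=D\coth D,\qquad \cM=\operatorname{sech}^2D,
\]
so that $\cT=\pa\Lambda^{-1}$ and $\cM=1+\cT^2$. The kernel of $\cT$ is $-\frac12\operatorname{csch}(\pi\alpha/2)$. The operators $\Lambda^{-1}$, $\pa^j\cM$, $\pa^{-2}(\Lambda-1)$ and $\Lambda+\cT\pa$ are convolutions with kernels in $L^1(e^{|\alpha|}d\alpha)$.

Let $\cH$ be the real algebra of traces on $\mathbb R+i$ of bounded holomorphic functions in the strip $0<\Im\zeta<1$ that are real on $\mathbb R$. Its elements have the form $f+i\cT f$ with $f$ real, and its real elements are constants.

Let $Z=X+iH$ be the trace of a conformal map from the strip onto the fluid, and let $U=u+iw$. Write
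\[
Z_\alpha=he^{i\theta},\qquad \rho=\log h,\qquad c=\sqrt h,\qquad U_\alpha/Z_\alpha=S+iq.
\]
Thus $h$ is a conformal measure of the depth, and $\partial_s=h^{-1}\pa$ is the arclength derivative. Since $\log Z_\alpha$ and $\bar U$ lie in $\cH$,
\begin{equation}\label{holo}
\theta=\Lambda^{-1}\rho_\alpha,\qquad w=-\Lambda^{-1}u_\alpha,\qquad H=\Lambda^{-1}(h\cos\theta).
\end{equation}
Let $D_t=\partial_t+b\pa$ be the material derivative and $a$ the Taylor coefficient, that is, the inward normal derivative of $\Pi$. On the surface, \eqref{euler} reads
\begin{equation}\label{surf}
D_tZ=U,\qquad D_tU=2i\Omega U-i+iae^{i\theta}.
\end{equation}
Differentiation in $\alpha$ gives $D_t\rho=S-b_\alpha$ and $D_t\theta=q$. With $A=a/h$ and $r=q+\cT S$, it gives the system
\begin{equation}\label{sys}
\begin{cases}
D_t\theta+\cT S=r,\\
D_tS+A\theta_\alpha-2\Omega\cT S=q^2-S^2-2\Omega r.
\end{cases}
\end{equation}

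It remains to determine $r$, $b$ and $a$. First, $(S-iq)e^{-2i\theta}=\bar U_\alpha/Z_\alpha\in\cH$. Substituting $q=r-\cT S$, this becomes
\begin{equation}\label{eq-r}
r\cos2\theta-\cT(r\sin2\theta)=-\sin2\theta\,\cM S-[\cT,\cos2\theta]S-[\cT,\sin2\theta]\cT S.
\end{equation}
Next, $2iw/Z_\alpha-b=(Z_t-\bar U)/Z_\alpha\in\cH$, whence
\begin{equation}\label{eq-b}
b_\alpha=2\big(h^{-1}w\sin\theta\big)_\alpha-2\Lambda\big(h^{-1}w\cos\theta\big).
\end{equation}
We fix the translation of $\alpha$ by requiring $b(t,-\infty)=0$. Finally, $Z_\alpha D_t\bar U-2iw\bar U_\alpha\in\cH$. By \eqref{surf} this says that $i(\Psi-ah-2w\bar U_\alpha)\in\cH$, where $\Psi=(1-2\Omega\bar U)Z_\alpha\in\cH$. Since $u_\alpha=\cM u_\alpha+\cT w_\alpha$, we obtain
\begin{equation}\label{eq-a}
ah=\cM\Re\Psi-2w\,\cM u_\alpha+2[\cT,w]w_\alpha .
\end{equation}
For $\Omega=0$, formulas of this kind for $a$ and $b$ are in \cite{HIT}.

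\section{Local well-posedness}\label{sec-local}

The local theory follows the usual energy method. We record it in a form that allows different states at $\pm\infty$. Put $W_j=\jb{\alpha}^{j+(1+\gamma)/2}$. Let $Y^k$ be the space of functions with $W_j\pa^jf\in L^2$ for $j\le k$. Let $X^k$ be the space of pairs $(\theta,S)$ with $\theta\in Y^k$ and $W_j\pa^jS\in H^{-1/2}$ for $j\le k$. The limits of $\rho$ and $u$ at $-\infty$ are given constants.

\begin{lemma}\label{lem-local}
Let $k\ge30$, and let the data in $X^k$ satisfy $\|\theta\|_\infty<\frac1{10}$ and $\inf a>0$. Then \eqref{sys} has a unique maximal solution in $L^\infty_{\rm loc}([0,t^*);X^k)\cap C([0,t^*);X^{k-1})$ with these two properties, and it defines a solution of \eqref{euler}. Locally uniformly in time,
\begin{equation}\label{tails}
|\partial_t\pa^j(\rho,u)|\le C\jb{\alpha}^{-1-j},\qquad 0\le j\le21.
\end{equation}
We have $t^*=\infty$ if $\|\theta\|_\infty\le\frac1{20}$, $a\ge\frac12$, and $\jb{\alpha}^{1+\gamma}(\rho_\alpha,u_\alpha)$ stays bounded in $W^{20,\infty}$ on bounded subsets of $[0,t^*)$.
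\end{lemma}

\begin{proof}
The space $Y^k$ is an algebra, and its elements satisfy $|\pa^jf|\le C\jb{\alpha}^{-1-\gamma/2-j}$ for $j<k$. After dilating the weights, $\cT$ has norm at most $2$ on each weighted $L^2$ space involved. Hence \eqref{eq-r} determines $r$. We then find $\rho$, $U$ and $b$ by integrating $\rho_\alpha=\Lambda\theta$, $U_\alpha=(S+iq)e^{\rho+i\theta}$ and \eqref{eq-b} from $-\infty$, and we find $a$ from \eqref{eq-a}.

The kernel of $[\cT,f]\pa$ is bounded by $C\|f_\alpha\|_{W^{1,\infty}}e^{-|\alpha-\alpha'|}$. With Moser's inequalities, this shows that $(\theta,S)\mapsto(r,b_\alpha,A_\alpha)$ is a smooth map from $X^k$ to $Y^k\times Y^{k-1}\times Y^{k-1}$. Its bounds are linear in the $X^k$ norm while the quantities in the continuation criterion are controlled; Lemma \ref{lem-tame} below is a quantitative version. The principal part of \eqref{sys} is symmetrized by $\int(A\theta^2+S\Lambda^{-1}S)$. Applying $W_j\pa^j$ as in Lemma \ref{lem-energy} therefore gives a closed Gronwall inequality in $X^k$, and one in $X^{k-1}$ for differences. These inequalities are stable under adding a small viscosity to both equations. Existence, uniqueness and the criterion follow. The equations for $D_t\rho$ and $D_tu$ then give \eqref{tails}.

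We check that \eqref{sys} implies \eqref{surf}. By \eqref{eq-b}, $U-bZ_\alpha\in\cH$, where $Z_\alpha:=e^{\rho+i\theta}$. So $\partial_t\log Z_\alpha-(U-bZ_\alpha)_\alpha/Z_\alpha$ lies in $\cH$. It is real by the first equation of \eqref{sys} and tends to zero at $-\infty$, hence it vanishes. We may thus define $Z$ by $D_tZ=U$. Its extension to the strip is univalent, since $|\arg Z'|<\frac\pi2$.

Let $V$ be the difference of the two sides of the second equation in \eqref{surf}. Then $\bar V\in\cH$ by \eqref{eq-a}, and $\Re(V_\alpha/Z_\alpha)=0$ by \eqref{sys}. Uniqueness in \eqref{eq-r}, applied to $V$ in place of $U$, gives $V_\alpha=0$. Also $V(-\infty)=0$. The Coriolis force is a gradient, so $\Pi$ is given by Bernoulli's law, and $V=0$ says that it is constant on the surface.
\end{proof}

From now on $R_\pm$ denotes $R_\pm(u,c)$ evaluated on the water wave, and $P_\pm=\partial_sR_\pm$.

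\begin{lemma}\label{lem-data}
Let $(h_0,u_0)\in\mathcal A_{\gamma,K}$, and let $\delta$ and $|\Omega|$ be small. Then \eqref{data} defines data in $X^{n+2}$. With $y=\delta X(0,\alpha)$, we have $\jb{y}\simeq\jb{\delta\alpha}$ and
\begin{gather*}
h=h_0(y)+O(\delta^2\jb{y}^{-2}),\qquad P_\pm\simeq\delta\jb{y}^{-1-\gamma},\\
|\pa^jP_\pm|\lesssim\delta^{1+j}\jb{y}^{-1-\gamma-j}\quad(j\le20),\qquad
\big\|(\jb{y}/\delta)^j\pa^j(\theta,S)\big\|_{L^2}^2\lesssim\delta\quad(j\le n).
\end{gather*}
The constants depend only on $\gamma$, $K$ and $n$.
\end{lemma}

\begin{proof}
Put $\zeta=\delta\alpha$ and $\Lambda_\delta=\delta D_\zeta\coth\delta D_\zeta$. By \eqref{holo} we must solve $y'=\Lambda_\delta(h_0\circ y)$. Let $y_0'=h_0(y_0)$ with $y_0(0)=0$, and let $f=h_0\circ y_0$. We seek $y=y_0(\zeta+\varphi)$ with $\varphi(0)=0$. The equation becomes
\[
\varphi'=\frac{(\Lambda_\delta-1)[f(\zeta+\varphi)]}{f(\zeta+\varphi)}.
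\]
Here $\Lambda_\delta-1$ is $\delta\partial_\zeta$ composed with an operator that is uniformly bounded on $Y^{N-2}$. So the right side is a contraction for $\varphi'$ in the unit ball of $Y^{N-2}$.

The operator $\Lambda_\delta-1$ is also $\delta^2\partial_\zeta^2$ composed with convolution by an exponentially localized kernel of fixed mass. Hence $|\partial_\zeta^j\varphi'|\lesssim\delta^2\jb{\zeta}^{-2-j}$ for $j\le N-6$. All the assertions now follow from $Z_\alpha=h_0(y)(1+\varphi')(1+i\delta h_0'(y))$, $u=u_0(y)$, \eqref{holo} and \eqref{RI}.
\end{proof}

\section{Global well-posedness}\label{sec-global}

\begin{theorem}\label{thm-global}
For $0<\gamma\le\frac23$ and $K\ge1$ there are $\mu_0,\Omega_0,C>0$ with the following property. If $(h_0,u_0)\in\mathcal A_{\gamma,K}$, $0<\mu\le\mu_0$ and $|\Omega|\le\Omega_0$, then \eqref{euler}--\eqref{data} has a classical solution for all $t\ge0$, unique in the class of Lemma \ref{lem-local}. The surface remains a graph, the Taylor coefficient is at least $\frac12$, and
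\begin{equation}\label{decay}
\frac{1}{C(1+\sqrt\mu\,t)^{3/2}}\le H\le C,\qquad |H_x|+|\partial_xu|\le\frac{C\sqrt\mu}{1+\sqrt\mu\,t}.
\end{equation}
\end{theorem}

\subsection{Weights and pointwise estimates}

By \eqref{tails}, the limits $R_\pm^l$ at $-\infty$ and $R_\pm^r$ at $+\infty$ do not depend on time. As long as $P_\pm>0$, the functions $R_\pm$ lie between these limits. Then $u$ and $h$ are bounded in terms of $K$, and
\[
g_+=R_+^r-R_+,\qquad g_-=R_--R_-^l
\]
are positive. With $p=1+1/\gamma$, define
\begin{equation}\label{weights}
\begin{gathered}
T=\delta t+M(g_+^{-p}+g_-^{-p}),\qquad \tau=\delta t+\tau_0,\qquad \nu=\delta/T,\\
\ell=\eta\,\delta^{-1}h^{-1/6}T^{4/7},\qquad \ell_*=\delta^{-1}h^{-1/6}T^{3/5}.
\end{gathered}
\end{equation}
The function $\nu$ will be the local size of the strain, and $\ell$ the weight carried by each derivative. We assume that on an interval $[0,t_1]$
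\begin{equation}\label{boot}
C_1^{-1}\nu T^{-\gamma}\le P_\pm\le C_1\nu,\qquad \ell^j|\pa^jP_\pm|\le\eta^{1/2}\nu\quad(1\le j\le20).
\end{equation}

The constants are chosen in the following order. First come $\tau_0\le1$, $M$ and $C_1$, which depend only on $\gamma$ and $K$; $M$ is so large that $T\ge1+\delta t\ge\tau$. Then $\eta$ is small in terms of these and $n$, and $|\Omega|\le\eta$. Last, $\delta$ is small in terms of $\eta$. Implicit constants never depend on $\eta,\Omega,\delta$ or $t_1$.

We have
\[
\pa\log T=k_+-k_-,\qquad k_\pm=Mp\,g_\pm^{-p-1}hP_\pm/T>0.
\]
Since $g_\pm^{-1}\lesssim T^{1/p}\le T^{2/5}$, assumption \eqref{boot} gives
\begin{equation}\label{slow}
k_\pm+\ell|\pa k_\pm|\lesssim h\delta T^{-3/5},\qquad |\rho_\alpha|\lesssim c\nu,\qquad \ell\,(k_\pm+c\nu)\lesssim\eta .
\end{equation}
Call a product of fixed powers of $h,T,\eta,\delta$ a \emph{size}. By \eqref{slow}, a size varies by a bounded factor on intervals of length $\ell\gtrsim\eta/\delta$, and its logarithmic derivative is $O(\delta)$. For a size $\omega$, write $f=\cO(\omega)$ if
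\[
|f|\lesssim\omega,\qquad \ell^j|\pa^jf|\lesssim\eta^{1/2}\omega\quad(1\le j\le J).
\]
Here $J$ starts at $20$ and drops by one for each derivative used. It never falls below $4$ in what follows.

Sizes multiply under products, and smooth functions of $\cO(1)$ quantities are $\cO(1)$. If $f=\cO(\omega)$, the kernel bounds of Section \ref{sec-der} give
\begin{equation}\label{rules}
f_\alpha,\ \cT f=\cO(\omega/\ell),\qquad (\Lambda^{\pm1}-1)f,\ (\cM-1)f=\cO(\omega/\ell^2).
\end{equation}

Put $v_\pm=\sigma_\pm/h$ and $D_\pm=D_t+v_\pm\pa$.

\begin{lemma}\label{lem-point}
Under \eqref{boot} we have $\rho_\alpha,\theta=\cO(c\nu)$, $\ u_\alpha,w=\cO(h\nu)$, $\ q=\cO(\nu/\ell)$, and
\begin{equation}\label{hydro}
a=\bar a+\cO(\ell^{-2}),\qquad S=\partial_su+\cO(\nu\ell^{-2}),\qquad b_\alpha=2S+\cO(\nu\ell^{-2}).
\end{equation}
The Riemann invariants satisfy
\begin{equation}\label{ric}
D_\pm R_\pm=F_\pm,\qquad D_\pm P_\pm=-(\partial_s\lambda_\pm)P_\pm+G_\pm,
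\end{equation}
where $F_\pm=\cO(c\nu\ell^{-2})$ and
\begin{equation}\label{source}
\frac{|F_\pm|}{g_\pm}+\frac{|G_\pm|+\ell|\pa G_\pm|}{P_\pm}\lesssim\eta^{-3}\delta^2\,\nu\,T^{-1/21}.
\end{equation}
Finally,
\begin{equation}\label{DtT}
D_t\log T=\nu-v_+k_++v_-k_-+O(\eta\nu),\qquad D_t\log A=S+O(\eta\nu).
\end{equation}
\end{lemma}

\begin{proof}
The functions $u_\alpha/h$ and $\rho_\alpha/c$ are combinations of $P_\pm$ with coefficients smooth in $(u,c)$. Induction on the number of derivatives gives the bounds for $u_\alpha$ and $\rho_\alpha$, and \eqref{holo} gives those for $\theta$ and $w$. Since $c\nu\lesssim1/\ell$, the bound for $q$ and \eqref{hydro} follow from $S+iq=h^{-1}e^{-i\theta}U_\alpha$, \eqref{eq-b}, \eqref{eq-a} and \eqref{rules}.

Now $D_t\rho=S-b_\alpha$ and $D_tu=-2\Omega w-a\sin\theta$ become
\[
D_tc+\tfrac c2\partial_su=\cO(c\nu\ell^{-2}),\qquad D_tu+2\bar ac\,\partial_sc-2\Omega c^2\partial_su=\cO(c\nu\ell^{-2}).
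\]
The left sides are those of \eqref{sw}, which gives the first equation in \eqref{ric}. The second follows from $[D_t,\partial_s]=-S\partial_s$, with $G_\pm=\cO(\nu c^{-1}\ell^{-3})$. Since $c^{-1}\ell^{-3}=\eta^{-3}\delta^3T^{-12/7}$ and $\frac{12}7-1-\gamma\ge\frac1{21}$, we get \eqref{source}. The formula for $D_t\log T$ follows from $D_tR_\pm=F_\pm-\sigma_\pm P_\pm$.

For the last formula, note that $D_tw=a\cos\theta-\bar a=\cO(\ell^{-2})$ and $\ell^{-2}\lesssim\nu$, so $D_tU=\cO(\nu)$. The commutator of $D_t$ with $\cM$ or $\Lambda^{-1}$ acts on $f_\alpha$ through a kernel containing the factor $b(\alpha)-b(\alpha')$. It therefore maps $\cO(\omega)$ to $O(\nu\omega/\ell)$. Applying $D_t$ to \eqref{eq-a} gives $D_t(ah)=ah(S-b_\alpha)+O(\eta h\nu)$, and $A=ah/h^2$.
\end{proof}

By \eqref{RI} and \eqref{hydro} we also have
\begin{equation}\label{SP}
S=\tfrac12(P_++P_-)+O(\eta\nu),\qquad \sqrt A\,\rho_\alpha=\tfrac12(P_+-P_-)+O(\eta\nu).
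\end{equation}

\subsection{Analysis along characteristics}

The next lemma is the only place in the proof of Theorem \ref{thm-global} where \eqref{strong} is used.

\begin{lemma}\label{lem-char}
There are $\tau_0$, $M$ and $C_1$, depending only on $\gamma$ and $K$, such that \eqref{boot} implies
\begin{equation}\label{strain}
2C_1^{-1}\nu T^{-\gamma}\le P_\pm\le\tfrac12C_1\nu,\qquad P_\pm\le\frac{7\delta}{5\tau},\qquad P_++P_-\ge\tfrac78\nu .
\end{equation}
\end{lemma}

\begin{proof}
In this proof $o(1)$ denotes a quantity that is small when $\Omega$ and then $\delta$ are small. By \eqref{source} and $T\ge\tau$, the time integrals of $|F_\pm|/g_\pm$ and $|G_\pm|/P_\pm$ along any curve are $o(1)$. This is the only way in which the constants of \eqref{boot} enter.

Label the integral curves of $D_\pm$ by the initial value of $\delta X$. Let $y_\pm$ be the labels of the two curves through a given point. Since $|D_\pm X|\le V$ for some $V=V(K)$,
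\[
y_+\le y_-\le y_++2V\delta t.
\]
Put $Y=1+\max(y_+,0)+\max(-y_-,0)$. Along its own characteristic, $g_\pm$ changes by a factor $1+o(1)$. Hence
\begin{equation}\label{labels}
g_+^{-p}+g_-^{-p}\simeq Y^{1+\gamma},\qquad Y\lesssim\jb{y_\pm}\lesssim Y+\delta t.
\end{equation}
By \eqref{RI} and \eqref{ric},
\begin{equation}\label{invP}
D_\pm\frac1{P_\pm}=\tfrac34+o(1)+\Big(\big(\tfrac14+o(1)\big)P_\mp-\frac{G_\pm}{P_\pm}\Big)\frac1{P_\pm}.
\end{equation}

\emph{Upper bounds.} Drop the positive term containing $P_\mp$ and use Lemma \ref{lem-data}. For small $\tau_0$ this gives
\begin{equation}\label{upper}
P_\pm\le\big(\tfrac43+o(1)\big)\delta/\tau,\qquad P_\pm\lesssim\delta\jb{y_\pm}^{-1-\gamma}.
\end{equation}
By \eqref{labels}, $P_\pm\lesssim M\nu$.

\emph{Lower bounds.} We treat $P_+$; the case of $P_-$ is symmetric. Let $I(t',t)$ be the integral of $(\frac14+o(1))P_-$ along the $+$ characteristic between the times $t'$ and $t$. By \eqref{upper}, $e^{I(t',t)}\le(\tau(t)/\tau(t'))^{1/3+o(1)}$. Integrating \eqref{invP},
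\begin{equation}\label{lower}
\delta/P_+\le\big(\tfrac98+o(1)\big)\tau+C\jb{y_+}^{1+\gamma}e^{I(0,t)}.
\end{equation}
For $\delta t'\le|y_+|/(4V)$ we have $\jb{y_-}\simeq\jb{y_+}$, so by \eqref{upper} these times contribute $O(1)$ to $I$. Therefore
\begin{equation}\label{Ibound}
e^{I(0,t)}\lesssim(1+\tau/\jb{y_+})^{1/2}.
\end{equation}
It follows that $\delta/P_+\lesssim(\tau+\jb{y_+})^{1+\gamma}\lesssim T^{1+\gamma}$.

\emph{The total strain.} By Definition \ref{def-data} there are $L,c_0>0$, depending only on $\gamma$ and $K$, such that the initial values, as functions of the label, satisfy
\[
R_-(L)-R_+(-L)\ge c_0,\qquad R_+(L)-R_-^r\ge c_0,\qquad R_+^l-R_-(-L)\ge c_0 .
\]
Each $R_\pm$ changes by $o(1)$ along its characteristic, and $R_+>R_-$ at every point. So $y_+\le-L$ and $y_-\ge L$ cannot both hold. By symmetry assume $y_+>-L$.

If $y_+<L$, the last term of \eqref{lower} is $O(\tau^{1/2})$. If $y_+\ge L$, then $R_+-R_-\ge c_0/2$, and so $\sigma_+-\sigma_-\gtrsim1$, along the whole characteristic. Since $R_-$ is bounded and
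\begin{equation}\label{cross}
D_+R_-=(\sigma_+-\sigma_-)P_-+F_-,
\end{equation}
we get $I(0,t)\lesssim1$. In both cases $\delta/P_+\le\frac87\delta t+CY^{1+\gamma}$, with $C$ independent of $M$. By \eqref{labels}, this is at most $\frac87T$ when $M$ is large. We fix such an $M$, and then $C_1$.
\end{proof}

\begin{lemma}\label{lem-log}
Under \eqref{boot} we have $\ell_*|\pa P_\pm|\lesssim P_\pm$. In particular,
\begin{equation}\label{gain}
\ell|\pa P_\pm|\lesssim\eta\,T^{-1/35}\nu .
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi_\pm=\ell_*\pa\log P_\pm$. Up to errors $O(\eta\nu)$, Lemma \ref{lem-point} gives
\[
(b+v_\pm)_\alpha=\tfrac34P_\pm+\tfrac54P_\mp,\qquad D_\pm\log h=-P_\mp,\qquad D_\pm\log T\le\nu .
\]
Divide the second equation of \eqref{ric} by $P_\pm$ and differentiate in $\alpha$. We obtain
\[
D_\pm\pi_\pm=-\mathfrak a_\pm\pi_\pm+\mathfrak b_\pm\pi_\mp+O\big(\ell_*h\nu^2+\ell_*|\pa G_\pm|/P_\pm\big),
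\]
where
\[
\mathfrak a_\pm\ge\tfrac32P_\pm+\big(\tfrac54-\tfrac16\big)P_\mp-\tfrac35\nu-C\eta\nu,\qquad |\mathfrak b_\pm|\le\tfrac14P_\mp+C\eta\nu .
\]
The forcing is $O(\nu)$ by \eqref{source}, because $\ell_*/\ell=\eta^{-1}T^{1/35}$. By \eqref{strain},
\[
\mathfrak a_\pm-|\mathfrak b_\pm|\ge\big(\tfrac56\cdot\tfrac78-\tfrac35-C\eta\big)\nu\ge\tfrac1{10}\nu,\qquad |\mathfrak b_\pm|\lesssim\nu .
\]
The supremum $\pi^*$ of $|\pi_\pm|$ over $[0,t_1]\times\mathbb R$ is finite by Lemma \ref{lem-data} and \eqref{tails}, and $|\pi_\pm|\lesssim1$ at $t=0$. Integration along characteristics gives $\pi^*\le(1-c_1)\pi^*+C$ for a fixed $c_1>0$.
\end{proof}

\subsection{Energy estimates}

For $0\le m\le n$ put
\[
\Theta_m=\ell^m\pa^m\theta,\qquad \Sigma_m=\ell^m\pa^mS,\qquad E_m=\int\big(A\Theta_m^2+\Sigma_m\Lambda^{-1}\Sigma_m\big)\,d\alpha,
\]
and $\cE^2=\sum_{m\le n}E_m$. Since $\pa\Sigma_j=\ell^{-1}\Sigma_{j+1}+j(\ell_\alpha/\ell)\Sigma_j$, we have $\|\Sigma_j\|_{L^2}\lesssim\cE$ for $j<n$. By \eqref{SP} and \eqref{strain},
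\begin{equation}\label{Slow}
S\ge\big(\tfrac7{16}-C\eta\big)\nu,
\end{equation}
so $\|\nu\|_{L^2}\lesssim\cE$. Write $f=\cO_k(\omega)$ if $f=\cO(\omega)$ and
\[
\|\nu\omega^{-1}\ell^j\pa^jf\|_{L^2}\lesssim\cE\qquad(0\le j\le k).
\]
The case $j=0$ is automatic. We use three rules.

\emph{Products.} If $f=\cO_k(\omega)$ and $g=\cO_k(\omega')$, then
\begin{equation}\label{GN}
\|\nu(\omega\omega')^{-1}\ell^{i+j}\,\pa^if\,\pa^jg\|_{L^2}\lesssim\eta^{1/2}\cE\qquad(i,j\ge1,\ i+j\le k+1).
\end{equation}
To see this, divide the line into intervals of length comparable to $\ell$ and rescale each to unit length. Apply Moser's product inequality to $f_\alpha$ and $g_\alpha$, and sum the squares. Consequently $fg=\cO_k(\omega\omega')$, and smooth functions of $\cO_k(1)$ quantities are $\cO_k(1)$.

\emph{Multipliers.} The operators $\cT$, $\Lambda^{-1}$ and $\pa^j\cM$ are bounded on $L^2$ with any size as weight. Hence they preserve $\cO_k(\omega)$, and $\Lambda$ maps $\cO_k(\omega)$ to $\cO_{k-1}(\omega)$.

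\emph{Commutators.} If $f=\cO_n(\omega)$ and $g=\cO_{n-1}(\omega')$, then $[\cT,f]g=\cO_n(\omega\omega')$, and
\begin{equation}\label{comm}
\big\|\nu(\omega\omega')^{-1}\ell^m\big(\pa^m[\cT,f]g-[\cT,\pa^mf]g\big)\big\|_{L^2}\lesssim\eta^{1/2}\cE\qquad(m\le n).
\end{equation}
Indeed, the intermediate Leibniz terms are covered by \eqref{GN}, applied to $g$ and $\cT g$. The remaining term is $[\cT,f]\pa(\pa^{m-1}g)$, and the kernel of $[\cT,f]\pa$ is $O(\eta^{1/2}\omega\ell^{-1}e^{-|\alpha-\alpha'|})$.

\begin{lemma}\label{lem-tame}
Under \eqref{boot},
\[
P_\pm,\ b_\alpha=\cO_{n-1}(\nu),\qquad A_\alpha=\cO_{n-1}(\nu/c),\qquad q=\cO_{n-1}(\nu/\ell),\qquad r=\cO_n(c\nu^2).
\]
Moreover $r=-2\theta S+O(\eta c\nu^2)$, and for $1\le m\le n$,
\begin{equation}\label{r-top}
\big\|(c\nu)^{-1}\ell^m\big(\pa^mr+2S\pa^m\theta+2\theta\cM\pa^mS\big)\big\|_{L^2}\lesssim\eta^{1/2}\cE .
\end{equation}
\end{lemma}

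\begin{proof}
Since $A\simeq c^{-2}$, the definition of $\cE$ gives $\theta=\cO_n(c\nu)$ and $S=\cO_{n-1}(\nu)$. The $H^{-1/2}$ bound on $\Sigma_n$ gives $\Lambda^{-1}S,\cM S=\cO_n(\nu)$. Hence $\cT S=\cO_{n-1}(\nu/\ell)$. Also $\rho_\alpha=\Lambda\theta=\cO_{n-1}(c\nu)$, so $h^e=\cO_n(h^e)$ for each fixed exponent $e$.

The right side of \eqref{eq-r} is $\cO_n(c\nu^2)$. On the left, the terms other than $r$ carry a factor $c\nu\lesssim\delta$. They can be absorbed, which gives $r=\cO_n(\nu)$. Substituting this back gives $r=\cO_n(c\nu^2)$, and
\[
r=-2\theta\cM S-[\cT,\sin2\theta]\cT S+\cO_n(c^2\nu^3).
\]
The two expansions of $r$ follow from \eqref{GN}, \eqref{comm} and $|\cT S|+|\cT^2S|\lesssim\nu/\ell$.

Next, $q=r-\cT S=\cO_{n-1}(\nu/\ell)$ and $U_\alpha=(S+iq)Z_\alpha=\cO_{n-1}(h\nu)$. This gives the bound for $P_\pm$. Also $w_\alpha=h(S\sin\theta+q\cos\theta)=\cO_{n-1}(h\nu/\ell)$, so $w=\cO_n(h\nu)$. Then \eqref{eq-b} gives the bound for $b_\alpha$. Finally $\Psi_\alpha=\cO_{n-1}(hc\nu)$, and the derivatives of the last two terms in \eqref{eq-a} are $\cO_{n-1}(h^2\nu^2)$. Thus $(ah)_\alpha=\cO_{n-1}(hc\nu)$, which gives the bound for $A_\alpha$.
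\end{proof}

The next lemma is the main step. Its point is that $C_0$ does not depend on $n$.

\begin{lemma}\label{lem-energy}
There is an absolute constant $C_0$ such that \eqref{boot} implies
\[
\frac{d}{dt}\cE^2\le C_0\frac\delta\tau\,\cE^2 .
\]
\end{lemma}

\begin{proof}
In this proof $C_*$ denotes absolute constants. By Lemma \ref{lem-point}, \eqref{SP} and \eqref{strain},
\begin{equation}\label{abs}
\|S\|_{W^{1,\infty}}+\|b_\alpha\|_{W^{1,\infty}}+\|\sqrt A\,\theta\|_\infty+\|A_\alpha/\sqrt A\|_\infty+\|D_t\log A\|_\infty\le C_*\delta/\tau .
\end{equation}

\emph{Step 1. The differentiated system.} Fix $m$, write $\Theta=\Theta_m$ and $\Sigma=\Sigma_m$, and put
\[
\kappa=\pa\log\ell=\tfrac47(k_+-k_-)-\tfrac16\rho_\alpha,\qquad d=b_\alpha-D_t\log\ell .
\]
By Taylor's formula, the kernel of $\ell^m\cT\ell^{-m}-\cT+m\kappa\cM$ and its derivative in $\alpha'$ are
$O(c\,\delta T^{-3/5}\ell^{-1}e^{-|\alpha-\alpha'|})$. Note that
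\begin{equation}\label{edge}
\delta T^{-3/5}\ell^{-1}\lesssim\eta^{-1}\delta^2T^{-41/35}\le\eta\,\delta/\tau .
\end{equation}
Applying $\ell^m\pa^m$ to \eqref{sys} therefore gives
\begin{equation}\label{diff}
\begin{aligned}
D_t\Theta+\cT\Sigma&=m\big(-d\,\Theta+\kappa\cM\Sigma\big)+f_1,\\
D_t\Sigma+A\Theta_\alpha-2\Omega\cT\Sigma&=m\big(-d\,\Sigma+(\kappa A-A_\alpha)\Theta-2\Omega\kappa\cM\Sigma\big)+f_2,
\end{aligned}
\end{equation}
with
\begin{equation}\label{fbound}
\|\sqrt Af_1\|_{L^2}+\|f_2\|_{H^{-1/2}}\le\frac\delta\tau\big(C_*E_m^{1/2}+C\eta^{1/2}\cE\big).
\end{equation}
Let us verify \eqref{fbound}. The Leibniz terms left over from $b\theta_\alpha$, $bS_\alpha$ and $A\theta_\alpha$ are multiples of
\[
\pa^ib_\alpha\,\pa^j\theta,\qquad \pa^ib_\alpha\,\pa^jS,\qquad \pa^iA_\alpha\,\pa^j\theta,\qquad i,j\ge1,\quad i+j=m.
\]
These and the intermediate terms of $\pa^m(q^2-S^2)$ gain $\eta^{1/2}$, by \eqref{GN} and Lemma \ref{lem-tame}. The term $2q\pa^mq$ is small in $H^{-1/2}$ because $q=\cO(\nu/\ell)$. There remain $-2S\Sigma$ and the two principal terms of $\pa^mr$ in \eqref{r-top}. Their numerical coefficients do not depend on $m$, so \eqref{abs} applies. The case $m=0$ is immediate.

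\emph{Step 2. The energy identity.} Pair \eqref{diff} with $(A\Theta,\Lambda^{-1}\Sigma)$. The terms $\cT\Sigma$ and $A\Theta_\alpha$ combine to $\int A_\alpha\Theta\Lambda^{-1}\Sigma$, and $\int\cT\Sigma\,\Lambda^{-1}\Sigma=0$. We also have the standard transport estimate
\[
\Big|\int b\Sigma_\alpha\Lambda^{-1}\Sigma\Big|\le C_*\|b_\alpha\|_{W^{1,\infty}}\|\Sigma\|_{H^{-1/2}}^2 .
\]
Put
\[
\phi=\sqrt A\,\Theta,\qquad \psi=\Lambda^{-1/2}\Sigma,\qquad \psi_1=\Lambda^{-1/2}\psi,\qquad \psi_2=\Lambda^{1/2}\cM\psi .
\]
Then $E_m=\int(\phi^2+\psi^2)$, and \eqref{abs} and \eqref{fbound} give
\begin{equation}\label{ident}
\tfrac12\frac{d}{dt}E_m\le m\,Q+\frac\delta\tau\big(C_*E_m+C\eta^{1/2}\cE^2\big),
\end{equation}
where
\[
Q=\int\Big(-d\phi^2-d\,\psi_1\Lambda^{1/2}\psi+\kappa\big(\sqrt A\,\phi(\psi_1+\psi_2)-2\Omega\psi_1\psi_2\big)-\frac{A_\alpha}{\sqrt A}\phi\psi_1\Big).
\]
It suffices to prove $Q\le C\eta(\delta/\tau)E_m$. We call errors of this size negligible.

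\emph{Step 3. The sign of $Q$.} If $\mathfrak m$ is a smooth symbol of order less than one, then $\mathfrak m'(D)$ has an integrable kernel. Hence $\|[\mathfrak m(D),g]\|_{L^2\to L^2}\le C\|g_\alpha\|_\infty$.

The symbols $\mathfrak m_j$ that send $\psi$ to $\psi_j$ satisfy $0<\mathfrak m_2\le\mathfrak m_1\le1$. Each $1-\mathfrak m_j^2$ vanishes only at the origin, and exactly to second order. So it is the square of a smooth odd symbol of order zero. Commuting, we find for $g\ge0$
\begin{equation}\label{garding}
\int g\psi_j^2\le\int g\psi^2+C\|g_\alpha\|_\infty\|\psi\|_{L^2}^2,\qquad j=1,2.
\end{equation}

Put $k=v_+k_+-v_-k_-\ge0$. By \eqref{hydro} and \eqref{DtT},
\[
d=\tfrac{11}6S-\tfrac47\nu+\tfrac47k+O(\eta\nu).
\]
By \eqref{slow}, Lemma \ref{lem-point} and \eqref{edge}, the $\alpha$-derivatives of $d$, $k$ and $S$ are $O(\eta\delta/\tau)$. So we may replace $\psi_1\Lambda^{1/2}\psi$ by $\psi^2$ in $Q$. In the term containing $k_\pm$ we may replace $A$ by $\bar A=\bar a/h$, by \eqref{hydro} and \eqref{edge}. Also $A_\alpha/\sqrt A=-\sqrt A\rho_\alpha+O(\eta\nu)$ and $\Omega\rho_\alpha=O(\eta\nu)$. Up to negligible errors, then,
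\begin{equation}\label{Q}
\begin{aligned}
Q={}&\int\big(\tfrac47\nu-\tfrac{11}6S\big)(\phi^2+\psi^2)+\int\sqrt A\rho_\alpha\,\phi\,\frac{5\psi_1-\psi_2}6\\
&+\tfrac47\int\big((k_+-k_-)\Phi-k(\phi^2+\psi^2)\big),
\end{aligned}
\end{equation}
where $\Phi=\sqrt{\bar A}\,\phi(\psi_1+\psi_2)-2\Omega\psi_1\psi_2$ is the energy flux.

With $\chi_\pm=\frac12(\psi_1\pm\psi_2)$,
\[
\Phi=\big(2\sqrt{\bar A}\,\phi\chi_+-2\Omega\chi_+^2\big)+2\Omega\chi_-^2 .
\]
The eigenvalues of the quadratic form in brackets solve $v^2+2\Omega v=\bar A$, so they are exactly $v_\pm$. Since $\bar A\gtrsim1$ and $\Omega$ is small, $v_-\le2\Omega\le v_+$. Therefore
\[
(k_+-k_-)\Phi\le k\big(\phi^2+\chi_+^2+\chi_-^2\big)=k\big(\phi^2+\tfrac12\psi_1^2+\tfrac12\psi_2^2\big).
\]
By \eqref{garding}, the last integral in \eqref{Q} is at most a negligible error.

For the middle integral, \eqref{SP} and $P_\pm>0$ give $|\sqrt A\rho_\alpha|\le S+O(\eta\nu)$. Also
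\[
\tfrac16|\phi(5\psi_1-\psi_2)|\le\tfrac12\big(\phi^2+\tfrac56\psi_1^2+\tfrac16\psi_2^2\big).
\]
Using \eqref{garding} again, we conclude that up to negligible errors
\[
Q\le\int\big(\tfrac47\nu-\tfrac43S\big)(\phi^2+\psi^2).
\]
This is nonpositive by \eqref{Slow}, because $\frac43\cdot\frac7{16}=\frac7{12}>\frac47$. Now sum \eqref{ident} over $m$ and take $\eta$ small in terms of $n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-global}}\label{sec-close}

At $t=0$ we have $T\simeq\jb{y}^{1+\gamma}$ and $\ell\lesssim\eta\jb{y}/\delta$. By Lemma \ref{lem-data}, and after enlarging $C_1$ if necessary, \eqref{boot} holds at $t=0$ with a factor two to spare. Also $\cE(0)^2\lesssim\delta$. By Lemma \ref{lem-point}, the data satisfy the hypotheses of Lemma \ref{lem-local} with $k=n+2$.

Suppose that \eqref{boot} holds on $[0,t_1]$. Lemma \ref{lem-char} improves its first part by a factor two. Lemmas \ref{lem-tame} and \ref{lem-energy} give
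\[
\|\ell^j\pa^jP_\pm\|_{L^2}\lesssim\delta^{1/2}\tau^{C_0/2},\qquad j\le n-1.
\]
Fix $(t,\alpha_0)$, and let $\ell,\nu,T$ denote the values there. Consider $f(x)=\nu^{-1}\ell\,(\pa P_\pm)(t,\alpha_0+\ell x)$ on $|x|\le1$. By \eqref{gain}, the last bound, and $\ell\gtrsim\eta/\delta$,
\[
\|f\|_{L^\infty}\lesssim\eta\,T^{-1/35},\qquad \|f\|_{H^{n-2}}\lesssim\eta^{-1/2}T^{1+C_0/2}.
\]
We now fix $n$ so that $\vartheta=20/(n-2)$ satisfies $\vartheta\le\frac16$ and $\vartheta(1+C_0/2)\le(1-\vartheta)/35$. This is possible because $C_0$ is absolute. Interpolation gives
\[
\|f\|_{C^{19}}\lesssim\|f\|_{H^{20}}\lesssim\|f\|_{L^2}^{1-\vartheta}\|f\|_{H^{n-2}}^{\vartheta}\lesssim\eta^{3/4}.
\]
For small $\eta$ this improves the second part of \eqref{boot} by a factor two.

By \eqref{hydro}, \eqref{SP} and \eqref{strain}, $D_t\log h\ge-\frac32\delta/\tau$, so $h\gtrsim\tau^{-3/2}$. In the rest of this paragraph, constants may depend on $\delta$ and on an upper bound for $t_1$. By \eqref{labels}, $T\simeq\jb{X}^{1+\gamma}$. Since $|b_\alpha|\lesssim\nu$ and $X_\alpha=h\cos\theta$, the function $b$ is bounded, and so $\jb{X}\simeq\jb{\alpha}$. By \eqref{upper}--\eqref{Ibound}, $P_\pm\simeq\jb{\alpha}^{-1-\gamma}$. Since $\gamma<1$, \eqref{tails} now shows that the improved bounds imply \eqref{boot} on a longer time interval. Thus \eqref{boot} holds on all of $[0,t^*)$. Lemma \ref{lem-point} then verifies the continuation criterion, and $t^*=\infty$.

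Finally, $H=h(1+O(\ell^{-2}))$ by \eqref{holo}, while $H_x=\tan\theta$ and $\partial_xu=\partial_su/\cos\theta$. This gives \eqref{decay}. \qed

\section{Rigorous justification of the shallow-water approximation for all time}\label{sec-just}

Let $(h^0,u^0)$ solve \eqref{sw} with data $(h_0,u_0)$. It is a global $C^1$ solution of positive depth, because the derivatives of its Riemann invariants satisfy \eqref{ric} without forcing, and so stay positive and decrease along characteristics.

Let $(h^*,u^*)(x/t)$ be the self-similar solution of \eqref{sw} with the same end states. Regard $\lambda_\pm$ as functions of $(R_+,R_-)$. The Riemann invariants $R_+^*$ and $R_-^*$ of this solution are the inverses, extended by constants, of the increasing functions
\begin{equation}\label{fan}
\begin{aligned}
\varrho&\mapsto\lambda_+\big(\varrho,\min(\varrho,R_-^r)\big),&&R_+^l\le\varrho\le R_+^r,\\
\varrho&\mapsto\lambda_-\big(\max(\varrho,R_+^l),\varrho\big),&&R_-^l\le\varrho\le R_-^r .
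\end{aligned}
\end{equation}
It consists of two rarefaction fans and the dry zone $R_+^l\le x/t\le R_-^r$, in which $h^*=0$ and $u^*=x/t$.

\begin{theorem}\label{thm-just}
The solution of Theorem \ref{thm-global} satisfies
\begin{equation}\label{error}
\sup_{t\ge0,\ x\in\mathbb R}\Big|\big(\sqrt H,u\big)(t,x)-\big(\sqrt{h^0},u^0\big)(\sqrt\mu\,t,\sqrt\mu\,x)\Big|\le C\mu,
\end{equation}
where $C$ depends only on $\gamma$ and $K$. Moreover, for each fixed $\mu\le\mu_0$,
\begin{equation}\label{asym}
\lim_{t\to\infty}\ \sup_{x\in\mathbb R}\big|(H,u)(t,x)-(h^*,u^*)(x/t)\big|=0 .
\end{equation}
\end{theorem}

\begin{proof}
The constant $\eta$ is now fixed. In the variables $(t,x)$ we have $D_t=\partial_t+u\partial_x$ and $\partial_s=\cos\theta\,\partial_x$. Hence Lemma \ref{lem-point} gives
\[
(\partial_t+\lambda_\pm\partial_x)R_\pm=\tilde F_\pm,\qquad |F_\pm|+|\tilde F_\pm|\lesssim\nu\ell^{-2}\lesssim\delta^3T^{-15/7}.
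\]
Let $R^0_\pm$ and $\lambda_\pm^0$ belong to $(h^0,u^0)(\delta t,\delta x)$, and put $e_\pm=R_\pm-R_\pm^0$. By \eqref{RI},
\[
(\partial_t+\lambda^0_\pm\partial_x)e_\pm=-\partial_xR_\pm\Big(\big(\tfrac34+O(\Omega)\big)e_\pm+\big(\tfrac14+O(\Omega)\big)e_\mp\Big)+\tilde F_\pm .
\]
Let $e^*$ be the supremum of $|e_\pm|$, which is finite. Since $\partial_xR_\pm>0$, the first term on the right decreases $|e_\pm|$ wherever $|e_\pm|\ge e^*/2$. Hence
\[
e^*\le\tfrac12e^*+\max_\pm\Big(\|e_\pm(0)\|_\infty+\int_0^\infty\|\tilde F_\pm\|_\infty\,dt\Big).
\]
By Lemma \ref{lem-data}, $e^*\lesssim\delta^2$. Together with $H=h(1+O(\ell^{-2}))$, this proves \eqref{error}.

To prove \eqref{asym}, fix a $+$ characteristic. Along it $R_+$ converges to a limit $\varrho$. By \eqref{cross}, $R_-$ converges too, and $cP_-$ is integrable in time. The label $y_-$ is nondecreasing along this curve, and there are two cases.

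If $y_-$ stays bounded, then \eqref{lower} and \eqref{Ibound} for $P_-$ give $P_-\gtrsim\delta/\tau$. This forces $c\to0$, that is, $R_-\to\varrho$.

If $y_-\to\infty$, then $R_-\to R_-^r$. Indeed, by \eqref{labels} we have $T\gtrsim\jb{y}+\tau$ on the characteristic of either family with label $y$. So the total change of the corresponding Riemann invariant along it tends to zero as $|y|\to\infty$.

Since $R_-\le\min(R_+,R_-^r)$ everywhere, in both cases $R_-\to\min(\varrho,R_-^r)$. As $\theta\to0$, the ratio $x/t$ along the characteristic tends to the value of the first function in \eqref{fan}. The limit $\varrho$ depends continuously on $y_+$, and tends to $R_+^l$ and $R_+^r$ as $y_+\to-\infty$ and $+\infty$. It therefore takes every value in between. Because $R_+$ is increasing in $x$, it follows that $R_+(t,x)-R_+^*(x/t)\to0$ uniformly in $x$. The same argument applies to $R_-$, and \eqref{asym} follows.
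\end{proof}

\end{document}
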